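# Finite-time blow-up of smooth solutions of the two-dimensional Oldroyd-B system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth periodic solutions of the two-dimensional incompressible Oldroyd-B system that blow up in finite time. There is no forcing, the fluid starts at rest, and the two viscosities and the relaxation time are arbitrary positive numbers. The stress and the velocity gradient become unbounded, while staying arbitrarily close to a uniform rest state in any prescribed $L^r$, $r<\infty$. The conformation tensor is positive definite outside a set of arbitrarily small measure, but not everywhere.

## 1. Introduction

Guan and Hu [8] recently proved global existence for a compressible Maxwell model with small analytic data. Like most of the global theory of Oldroyd models without stress diffusion, their result is perturbative. The question behind this theory is whether smooth solutions can break down when the data are large.

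We study this question for the basic model, the incompressible Oldroyd-B system on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$:

$$
\begin{gathered}
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+\operatorname{div}\mathbf T,\qquad \operatorname{div}u=0,\\
\tau\big(\partial_t\mathbf T+u\cdot\nabla\mathbf T-\nabla u\,\mathbf T-\mathbf T\,\nabla u^\top\big)+\mathbf T=\mu(\nabla u+\nabla u^\top).
\end{gathered}\tag{1.1}
$$

Here $\nu,\mu,\tau>0$, the stress $\mathbf T$ is symmetric, and $(\nabla u)_{ij}=\partial_ju_i$. The conformation tensor is $A=I+\tau\mathbf T/\mu$.

### Known results

- Guillopé and Saut [9] proved local well-posedness, and global existence for small data.
- Chemin and Masmoudi [2] showed that a smooth planar solution continues as long as $\int(\|\mathbf T\|_{L^\infty}+\|\mathbf T\|_{L^2}^2)\,dt$ is finite. Lei, Masmoudi and Zhou [12] replaced $L^\infty$ by BMO. Both results allow any symmetric initial stress. See [11] for creeping flow.
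- For large data, Lions and Masmoudi [13] obtained global weak solutions of the corotational variant. Constantin and Kliegl [3] obtained global smooth planar solutions after adding stress diffusion.
- In the negative direction, mild ill-posedness in $L^\infty$ [6] and splash singularities of a free boundary [5] are known.

See [15] for a recent account. To my knowledge, no smooth finite-energy solution of (1.1) on a fixed domain was known to lose regularity, in two or three dimensions.

### The result

**Theorem 1.** *Let $\nu,\mu,\tau>0$ and $0<c_0<\nu/\mu$, and put $\bar A(t)=1+(c_0-1)e^{-t/\tau}$. There is $T_0>0$ with the following property. For every $T\in(0,T_0]$, $r\in[2,\infty)$ and $\varepsilon_0>0$, system (1.1) has a solution in $C^\infty([0,T)\times\mathbb T^2)$ with $u(0)=0$ such that*

$$
\lim_{t\uparrow T}\|\mathbf T(t)\|_{L^\infty}=\infty,\qquad \limsup_{t\uparrow T}\|\nabla u(t)\|_{L^\infty}=\infty,\tag{1.2}
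$$

$$
\sup_{0\le t<T}\big(\|\nabla u(t)\|_{L^r}+\|A(t)-\bar A(t)I\|_{L^r}\big)\le\varepsilon_0.\tag{1.3}
$$

Thus global regularity for general smooth data fails for every choice of the parameters. No bound on $(\nabla u,\mathbf T)$ in $L^\infty_tL^r_x$ with $r<\infty$ is a continuation criterion. If $\mu<\nu$ we may take $c_0=1$, and then blow-up occurs from data arbitrarily small in $L^r$.

Trivial extension gives blow-up on $\mathbb T^3$. Replacing the planar stress by $\mathbf T-(\operatorname{tr}\mathbf T)I$ and adjusting the pressure gives blow-up for the lower-convected model.

**Scope.** By (1.3), $A$ is positive definite outside a set of measure $O(\varepsilon_0^r)$. Inside that set it has a large negative eigenvalue, and the proof needs this. Global regularity under the physical restriction that $A(0)$ be positive definite everywhere is not decided here.

### Method

A negative eigenvalue of $A$ causes a short-wave instability, classical when $\nu=0$ [10]. We use it to grow a very small perturbation into a thin shear layer. The layer carries a much larger negative eigenvalue, which then amplifies a much thinner layer, and so on.

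Cascades of this kind go back to Córdoba and Martínez-Zoroa [4]. They underlie the recent unforced Euler constructions of OpenAI (see [16]) and of Alpöge, Buckmaster and Coiculescu [1]. As in [16], every stage of our construction is an exact solution. We correct each layer to high order against a sharp linear growth rate, following Grenier [7].

The main obstacle is that a new layer amplifies errors far more than it can amplify the next layer. We therefore remove the errors by solving a two-point boundary value problem in time. An energy identity specific to two dimensions gives polynomial bounds for this problem whenever the total stress satisfies a one-sided bound. The layers are oriented so as to preserve that bound.

## 2. Lagrangian formulation

Use the variables $\nu t$, $u/\nu$, $p/\nu^2$ and $\sigma=\nu^{-2}(\mathbf T+\mu I/\tau)$. With $D_t=\partial_t+u\cdot\nabla$, system (1.1) becomes

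$$
D_tu+\nabla p=\Delta u+\operatorname{div}\sigma,\qquad \operatorname{div}u=0,\qquad D_t\sigma=\nabla u\,\sigma+\sigma\nabla u^\top-\alpha\sigma+\beta I,\tag{2.1}
$$

where $\alpha=1/(\nu\tau)$, $\beta=\mu/(\nu^3\tau^2)$ and $A=\alpha\sigma/\beta$.

The uniform state is $\bar\sigma(t)I$, where $\bar\sigma'+\alpha\bar\sigma=\beta$ and $0<\bar\sigma(0)<\alpha$. Fix $c>0$ and $T_0\le1/(8\alpha)$ such that $\bar\sigma\le\alpha-4c$ on $[0,T_0]$. Fix $T\le T_0$ and $r$. Constants may depend on these parameters. Matrix norms are Frobenius norms, and $\lambda_-\le\lambda_+$ are the eigenvalues of a symmetric matrix.

A **state** is a smooth triple $Z=(X,p,S)$ of functions of $(t,a)\in[0,T]\times\mathbb T^2$, where $X-a$ is periodic, $\dot X(0)=0$, $\int p\,da=0$ and $S$ is symmetric. A dot denotes $\partial_t$ at fixed $a$. Let $\|Z\|_j$ be the space-time $C^j$ norm of $(X-a,p,S)$. Put

$$
F=\nabla X,\qquad g=g(F)=(\operatorname{cof}F)^\top\operatorname{cof}F,\qquad \Pi=\dot Fg+FS-p\operatorname{cof}F,
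$$

$$
\mathcal F(Z)=\big(\ddot X-\operatorname{div}\Pi,\ \det F-1,\ \dot S+\alpha S-\beta g\big).
$$

In two dimensions $\operatorname{cof}$ is linear, so $\mathcal F$ is a cubic polynomial. Also put

$$
L=\dot F(\operatorname{cof}F)^\top,\qquad\sigma=FSF^\top,\qquad\Sigma=\sigma+L+L^\top .
$$

The **margin** of $Z$ is $\alpha-\max_{t,a}\big(\lambda_+(\Sigma)+|p|\big)$.

If $\det F=1$, then $X(t)$ is an area-preserving diffeomorphism, and we may view any function as a function of $x=X(t,a)$. Then $u=\dot X$ satisfies $\nabla_xu=L$, and $\Pi=(L+\sigma-pI)F^{-\top}$. By Piola's identity, $\mathcal F(Z)=0$ gives a solution of (2.1) with $u(0)=0$. We call such a state a **solution**.

For a variation $z=(\eta,q,s)$, write

$$
D\mathcal F(Z)z=\big(\ddot\eta-\operatorname{div}\delta\Pi,\ \operatorname{cof}F:\nabla\eta,\ \dot s+\alpha s-\beta\,\delta g\big)=(f,h,G).\tag{2.2}
$$

Suppose that $\det F=1$, $h=0$ and $G=0$. Set

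$$
w=\dot\eta,\qquad H=\nabla_x\eta,\qquad W=\nabla_xw,\qquad B=FsF^\top .
$$

Then $\operatorname{tr}H=0$, $\delta\operatorname{cof}F=-H^\top F^{-\top}$ and $\delta g=-F^{-1}(H+H^\top)F^{-\top}$. Hence

$$
\dot H=W-HL,\qquad \dot B=LB+BL^\top-\alpha B-\beta(H+H^\top),\tag{2.3}
$$

$$
\dot w=\operatorname{div}_x(W+M-qI)+f,\qquad M=H\sigma-L(H+H^\top)+pH^\top+B.\tag{2.4}
$$

Since $\operatorname{div}_xw=\operatorname{tr}(HL)=\operatorname{div}_x(L\eta)$, the field $v=w-L\eta$ is divergence free. In the variables $(t,x)$ it solves the Stokes system

$$
\partial_tv-\Delta v+\nabla q=f+\operatorname{div}\big(M+\nabla(L\eta)-v\otimes u\big)-\dot L\eta-Lw.\tag{2.5}
$$

## 3. From approximate to exact solutions

Define Hilbert spaces $\mathbb E$ and $\mathbb F$ by

$$
\begin{aligned}
\mathbb E:&\quad \eta\in H^1_tH^1\cap H^2_tH^{-1},\quad q\in L^2_tL^2,\quad s\in H^1_tL^2,\\
\mathbb F:&\quad f\in L^2_tH^{-1},\quad h\in H^1_tL^2\cap H^2_tH^{-2},\quad G\in L^2_tL^2,
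\end{aligned}
$$

with $q,h$ of zero spatial mean and $s,G$ symmetric. Let $\mathbb E_0\subset\mathbb E$ be defined by

$$
\dot\eta(0)=0,\qquad s(0,a)\in\mathbb RI,\qquad\operatorname{tr}s(T,a)=0,\tag{3.1}
$$

and let $\mathbb F_0\subset\mathbb F$ be defined by $\dot h(0)=0$. Let $\mathbb P$ be the Leray projection, which retains constants. For a state $Z$ define

$$
\mathcal L_Z:\mathbb E_0\to\mathbb F_0\times\mathbb PH^1,\qquad 
\mathcal L_Zz=\Big(D\mathcal F(Z)z,\ \mathbb P\big[(\operatorname{cof}F)^\top\eta\big]_{t=T}\Big).
$$

This operator is bounded. On $\{\|Z\|_5\le R\}$, with $R\ge2$, it depends on $Z$ with Lipschitz constant at most $R^C$.

**Lemma 2.** *Let $R\ge2$, and let $Z$ be a state with $\det F=1$, margin at least $c$, and $\|Z\|_5\le R$. Then $\mathcal L_Z$ is invertible and $\|\mathcal L_Z^{-1}\|\le R^C$.*

**Proof.** *Reduction.* Let $\mathcal L_Zz=(f,h,G,\zeta)$. Note that $\operatorname{cof}F:\nabla\eta=\operatorname{div}(F^{-1}\eta)$. Subtracting $F(\nabla\Delta^{-1}h+\zeta)$ from $\eta$ therefore reduces us to $h=0$ and $\eta(T)=0$. This preserves (3.1), because $\dot F(0)=0$ and $\dot h(0)=0$.

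Next remove $G$ by solving $\dot s+\alpha s=G$, integrating the trace-free part from $0$ and the trace from $T$. Both reductions cost a factor $R^C$.

*Energy identity.* For a trace-free $2\times2$ matrix $H$, both $H^2$ and $HH^\top+H^\top H$ are multiples of $I$. Since $\operatorname{tr}L=0$, it follows that $LH^\top:H=0$ and $-LH:H=HL:H$. Thus

$$
(W+M):H=\tfrac12\partial_t|H|^2+H\Sigma:H+p\operatorname{tr}H^2+B:H.
$$

Moreover $\operatorname{cof}B=(\operatorname{tr}B)I-B$ and $\det B=\det s$, so (2.3) gives

$$
(\partial_t+2\alpha)\det s=2\beta\,B:H.
$$

Define

$$
\mathcal E=\int\Big(\frac12|H|^2+w\cdot\eta+\frac{\det s}{2\beta}\Big)da .
$$

Testing (2.4) with $\eta$ yields

$$
\dot{\mathcal E}+2\alpha\mathcal E=\int\Big(\alpha|H|^2-H\Sigma:H-p\operatorname{tr}H^2+|w|^2+2\alpha\,w\cdot\eta\Big)da+\langle f,\eta\rangle.\tag{3.2}
$$

The first three terms of the integrand sum to at least $c|H|^2$. By (3.1), $\det s(0)\ge0\ge\det s(T)$. Together with $w(0)=0$ and $\eta(T)=0$, this gives $\mathcal E(0)\ge0\ge\mathcal E(T)$.

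Multiply (3.2) by $e^{2\alpha t}\in[1,2]$ and integrate. Since $\|\eta\|_{L^2L^2}\le T\|w\|_{L^2L^2}$ and $4\alpha T\le\frac12$, we obtain

$$
c\|H\|_{L^2L^2}^2+\tfrac12\|w\|_{L^2L^2}^2\le2\|f\|_{L^2H^{-1}}\|\eta\|_{L^2H^1}.
$$

Hence $\|\eta\|_{L^2H^1}+\|w\|_{L^2L^2}\le R^C\|f\|$. The equation for $s$ and (3.1) give the same bound for $\|s\|_{H^1L^2}$.

The right side of (2.5) is now bounded by $R^C\|f\|$ in $L^2H^{-1}$, and $v(0)=0$. The standard Stokes estimate controls $v$ in $L^2H^1$, $\partial_tv$ in $L^2H^{-1}$ and $q$ in $L^2L^2$. We conclude that $\|z\|_{\mathbb E}\le R^C\|\mathcal L_Zz\|$.

*Surjectivity.* The estimate did not use that $Z$ is a solution. It also holds with $\beta$ replaced by any number in $[0,\beta]$. When that number is zero, the reduced problem has $s=0$, and we omit $\det s$ from $\mathcal E$.

First deform $S$ linearly to $S-Qg$, with $Q$ a large constant. Then let $\theta$ decrease from $1$ to $0$ in

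$$
X_\theta(t)=X(\theta t),\qquad p_\theta=\theta p,\qquad S_\theta=\theta S-Q\,g(\nabla X_\theta),\qquad\beta_\theta=\theta\beta .
$$

For large $Q$ the margin stays at least $c$. We obtain a continuous path of injective operators with closed range, along which the index is constant.

At $\theta=0$, the reduced problem in the variable $x$ is

$$
\ddot\eta-\Delta\dot\eta+Q\Delta\eta+\nabla q=f,\qquad\operatorname{div}\eta=0,\qquad\dot\eta(0)=\eta(T)=0.
$$

Each Fourier mode is a linear two-point problem for an ordinary differential equation, for which uniqueness implies solvability. The range is therefore dense as well as closed, so the index is zero. ∎

**Lemma 3.** *There are constants $C_0$ and $k_j$, $j\ge0$, with the following property. Let $R\ge2$, and let $Z$ be a state with margin at least $2c$ and $\|Z\|_6\le R$. Assume that $(X-a,p,S)$ has spatial frequencies at most $R$, and that*

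$$
\varrho:=\|\mathcal F(Z)\|_{C^6}\le R^{-C_0}.
$$

*Then there is a solution $Z'$ with $\|Z'-Z\|_{L^2L^2}\le R^{C_0}\varrho$ and $\|Z'\|_j\le R^{k_j}$ for all $j$.*

**Proof.** *Invertibility.* Let $h=\det F-1$, which has zero mean. Following Moser [14], let $\psi(t,\cdot)$ be the time-one map of the vector fields $-\nabla\Delta^{-1}h/(1+\theta h)$, $0\le\theta\le1$. Then

$$
\det\nabla(X\circ\psi)=1,\qquad\dot\psi(0)=0,\qquad\|X\circ\psi-X\|_{C^5}\le CR\varrho .
$$

If $C_0$ is large, Lemma 2 applies to $(X\circ\psi,p,S)$. A Neumann series then gives $\|\mathcal L_Z^{-1}\|\le R^C$, with $C$ independent of $C_0$.

*Analytic weights.* Let $\omega(\xi)=(1+\rho|\xi|)^4e^{\rho|\xi|}$, with $0<\rho\le1/R$. The multiplier $\omega(D)$ preserves the boundary conditions, and

$$
|\omega(\xi+\xi')/\omega(\xi)-1|\le e^{5\rho|\xi'|}-1.
$$

The coefficients of $\mathcal L_Z$ have frequencies at most $3R$. Expanding them in Fourier series gives

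$$
\|\omega(D)\mathcal L_Z\omega(D)^{-1}-\mathcal L_Z\|\le\rho R^C .
$$

Fix $\rho=R^{-C_1}$ with $C_1$ large. Then $\mathcal L_Z$ is also invertible, with bound $R^C$, between the spaces normed by $\|\omega(D)\,\cdot\,\|$.

*Contraction.* For $k=0$ and $k=-2$, the norm $\|\omega(D)f\|_{H^k}$ is equivalent, within a factor $C\rho^{-4}$, to the algebra norm $\|e^{\rho|D|}f\|_{H^{k+4}}$. Write

$$
\mathcal F(Z+z)=\mathcal F(Z)+D\mathcal F(Z)z+\mathcal Q(z).
$$

The nonlinear terms in $\Pi$ and $g$ are products of two or three of $\nabla\eta,s,\nabla\dot\eta,q$, with at most one factor from the last two. The first two belong to $H^1_t\subset L^\infty_t$. The second component of $\mathcal Q$ is $\det\nabla\eta$, which is controlled because $H^1_t$ and $H^2_t$ are algebras. Its time derivative vanishes at $t=0$.

Thus $\mathcal Q$ is a sum of quadratic and cubic maps $\mathbb E_0\to\mathbb F_0$ with weighted norms at most $R^C$. The weighted norm of $\mathcal F(Z)$ is at most $C\varrho$. For $C_0$ large, the map

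$$
z\mapsto-\mathcal L_Z^{-1}\big(\mathcal F(Z)+\mathcal Q(z),\,0\big)
$$

is a contraction on a ball of radius $R^C\varrho$. Its fixed point gives $\mathcal F(Z')=0$ for $Z'=Z+z$.

*Regularity.* Because of the exponential weight, the spatial derivatives of order $j$ of $X'-a$, $\dot X'$ and $S'$ are continuous and bounded by $R^{C_j}$. Since $\det F'=1$, the same holds for the Eulerian fields $u'$ and $\sigma'$. These solve (2.1), so $p'=\Delta^{-1}\operatorname{div}\operatorname{div}(\sigma'-u'\otimes u')$. Differentiating (2.1) and $\dot X'=u'(t,X')$ repeatedly gives smoothness in time and the stated polynomial bounds. ∎

## 4. The induction

Fix $\phi\in C_c^\infty(-1,1)$ with $0\le\phi\le1=\phi(0)$. For $\Gamma\ge2$, the state

$$
X=a,\qquad p=0,\qquad S=\operatorname{diag}\Big(\bar\sigma(t)-(\Gamma+\bar\sigma(T))\,e^{\alpha(T-t)}\phi(\Gamma^{2r}a_2),\ \bar\sigma(t)\Big)\tag{4.1}
$$

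is a solution, because $\operatorname{div}S=0$. It satisfies $\|\sigma-\bar\sigma I\|_{L^r}\le C/\Gamma$. Fix exponents $K_j\ge130\,r\,k_j$ so large that (4.1) satisfies $\|Z\|_j\le\Gamma^{K_j}$ for all $j$ and all $\Gamma\ge2$.

We say that a solution has **level** $\Gamma$ if:

- **(a)** its margin is at least $3c+1/\Gamma$;
- **(b)** $\min_a\lambda_-(\sigma(T,a))=-\Gamma$, and $\lambda_+(\sigma(T,a))\ge-\Gamma^{3/5}$ for all $a$;
- **(c)** $|L|+|\dot L|+|p|\le\Gamma^{3/5}$ on $[0,T]\times\mathbb T^2$;
- **(d)** $\|Z\|_j\le\Gamma^{K_j}$ for all $j$.

For large $\Gamma$, the solution (4.1) has level $\Gamma$. Put

$$
t_\Gamma=T-\Gamma^{-1}(\log\Gamma)^3 .
$$

**Proposition 4.** *For every $N\ge3$ there is $\Gamma_N^*$ with the following property. If $Z$ has level $\Gamma\ge\Gamma_N^*$, then there is a solution $Z'$ of level $\Gamma'\ge2\Gamma$ such that:*

1. *on $[0,t_\Gamma]\times\mathbb T^2$ we have $\|Z'-Z\|_{C^N}+\|(L'-L,\sigma'-\sigma)\|_{L^\infty}\le1/\Gamma$;*
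2. *$\|(L'-L,\sigma'-\sigma)(t)\|_{L^r}\le1/\Gamma$ for all $t\in[0,T]$;*
3. *$\|\sigma'(t)\|_{L^\infty}\ge\Gamma/2$ for $t\in[t_\Gamma,T]$, and $\|L'(t_{\Gamma'})\|_{L^\infty}\ge\Gamma$.*

**Proof of Theorem 1.** Start from (4.1) with a large level $\Gamma_0\ge\Gamma_3^*$. Iterating the proposition gives solutions $Z_i$ of levels $\Gamma_i\ge2^i\Gamma_0$. At step $i$, use the largest $N\le i+3$ with $\Gamma_N^*\le\Gamma_i$. These values of $N$ tend to infinity, and $t_i:=t_{\Gamma_i}$ increases to $T$.

By item 1, the $Z_i$ converge with all derivatives on compact subsets of $[0,T)\times\mathbb T^2$. The limit gives a smooth solution of (2.1) with $u(0)=0$.

Since $X(t)$ preserves area, item 2 gives

$$
\|\nabla u(t)\|_{L^r}+\|\sigma(t)-\bar\sigma(t)I\|_{L^r}\le C/\Gamma_0,
$$

which is (1.3) for large $\Gamma_0$.

On $[0,t_{i+1}]$, the limit $(L,\sigma)$ differs from $(L_{i+1},\sigma_{i+1})$ by at most $1$. By item 3, $\|\sigma(t)\|_{L^\infty}\ge\Gamma_i/2-1$ on $[t_i,t_{i+1}]$, and $\|\nabla u(t_{i+1})\|_{L^\infty}\ge\Gamma_i-1$. This proves (1.2). ∎

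## 5. Proof of Proposition 4

Throughout, $\Gamma$ is large. Set

$$
\epsilon=e^{-(\log\Gamma)^2},\qquad\gamma=\epsilon^{-1/(10r)}\le\epsilon^{-1/20},\qquad J=[t_\Gamma,T],
$$

$$
\Lambda=\Gamma+\Gamma^{3/4},\qquad E(t)=e^{\Lambda(t-T)} .
$$

We write $x\preceq y$ for $x\le\Gamma^Cy$. Here $C$ may depend on the number of derivatives and iteration steps involved, but not on $Z$ or $\Gamma$. Any positive power of $\epsilon$ absorbs such factors. A quantity is **negligible** if each of its $C^j$ norms is $O(\epsilon^k)$ for every $k$. For a given $N$ we use only finitely many of these estimates, and they determine $\Gamma^*_N$.

In Steps 1–5, all perturbations and source terms are smooth and vanish near $t_\Gamma$.

By (a)–(c), $|\lambda_+(\sigma(T))|\le C\Gamma^{3/5}$ and $|\dot\sigma|\le C\Gamma^{3/5}(1+|\sigma|)$. Hence on $J\times\mathbb T^2$,

$$
|\sigma(t,a)-\sigma(T,a)|\le\Gamma^{2/3},\qquad|\sigma|\le\Gamma+2\Gamma^{2/3}.\tag{5.1}
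$$

### Step 1. The forward growth rate

Let $\mathbb E_*$ and $\mathbb F_*$ be the spaces of Section 3 on the interval $J$, with time measure $E^{-2}dt$. Let $\|\cdot\|_*$ be the corresponding $L^2_tL^2$ norm.

**Lemma 5.** *For data with $\int h\,da=0$, system (2.2) on $J$ has a unique smooth solution vanishing near $t_\Gamma$. It satisfies $\|z\|_{\mathbb E_*}\preceq\|(f,h,G)\|_{\mathbb F_*}$.*

**Proof.** Reduce to $h=G=0$ as in Lemma 2, now integrating $G$ forward from $t_\Gamma$.

Since $\partial_t(F^{-1}\eta)=F^{-1}v$, the unknowns $\eta$ and $s$ are given by time integrals of $v$ and $\nabla v$ with smooth coefficients. Apart from $f$, the right side of (2.5) is therefore bounded in $H^{k-1}$ by a multiple of $\|v(t)\|_{H^k}+\int_{t_\Gamma}^t\|v\|_{H^{k+1}}$. Picard iteration for the Stokes system gives a unique smooth solution.

For the estimate, (2.3) and (c) give

$$
(\Lambda-\Gamma^{3/5})\|H\|_*\le\|W\|_*,\qquad\|B\|_*\le\|H\|_* .
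$$

By (5.1), it follows that

$$
\|M\|_*\le(\Gamma+3\Gamma^{2/3})\|H\|_*\le\big(1-\tfrac12\Gamma^{-1/4}\big)\|W\|_* .
$$

Let $\mathsf f$ be the weighted $L^2_tH^{-1}_x$ norm of $f$. Test (2.4) with $E^{-2}w$ and use $\operatorname{div}_xw=\operatorname{tr}(HL)$. This gives

$$
\Lambda\|w\|_*^2+\tfrac12\Gamma^{-1/4}\|W\|_*^2\le\Gamma^{-2/5}\|q\|_*\|W\|_*+\mathsf f\,\big(\|w\|_*+\|W\|_*\big).\tag{5.2}
$$

Since $L^2$ is a multiple of $I$, we have $\operatorname{tr}(HL^2)=0$. Therefore

$$
\operatorname{div}_x\dot w=D_t\operatorname{tr}(HL)+\operatorname{tr}(WL)=2\operatorname{div}_x(Lw)+\operatorname{tr}(H\dot L).
$$

Taking the divergence of (2.4) now yields

$$
\|q\|_*\le C\big(\|W\|_*+\Gamma^{3/5}\|w\|_*+\mathsf f\big).
$$

The resulting terms $C\Gamma^{-2/5}\|W\|_*^2$ and $C\Gamma^{1/5}\|w\|_*\|W\|_*$ are absorbed by the left side of (5.2). Thus $w,W,H,B,q$ all have norms $\preceq\mathsf f$. Integration bounds $\eta$, and the equations bound $\ddot\eta$ and $\dot s$. ∎

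### Step 2. Orientation of the layer

Choose $a_*$ with $\lambda_-(\sigma(T,a_*))=-\Gamma$, and let $e$ be a corresponding unit eigenvector. Then $\sigma(T,a_*)=-\Gamma e\otimes e+O(\Gamma^{3/5})$. A star on a field denotes its value at $a_*$. With $\theta=\Gamma^{-1/8}$, put

$$
e_1(T)=e^\perp\cos\theta-e\sin\theta,\qquad e_2(T)=e\cos\theta+e^\perp\sin\theta .
$$

Let $m$ and $n$ be the unit vectors along $F_*(T)^{-1}e_1(T)$ and $F_*(T)^\top e_2(T)$. They are orthogonal. Since $\det F_*=1$, the formulas

$$
F_*m=l\,e_1,\qquad F_*^{-\top}n=l\,e_2
$$

define a length $l(t)>0$ and an orthonormal frame $e_1(t),e_2(t)$.

Let $L_{ij}(t)$ and $\sigma_{ij}(t)$ be the components of $L_*$ and $\sigma_*$ in this frame. Then $\dot e_1=L_{21}e_2$ and $\dot e_2=-L_{21}e_1$. The frame turns by at most $\Gamma^{3/5}|J|$ on $J$, so (5.1) gives

$$
\sigma_{22}=l^{-2}S_{*nn}=-\Gamma+O(\Gamma^{3/4}),\qquad\sigma_{12}\ge\tfrac12\Gamma^{7/8}\qquad\text{on }J.\tag{5.3}
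$$

### Step 3. Thin perturbations

Let $\mathcal If(t)=\beta\int_{t_\Gamma}^te^{-\alpha(t-t')}f(t')\,dt'$. From now on $z=(\eta,q)$, and we set

$$
s[\eta]=\mathcal I\big(g(F+\nabla\eta)-g(F)\big).
$$

Then the third equation holds exactly, and

$$
\mathcal F\big(Z+(\eta,q,s[\eta])\big)=\big(\mathcal Az+\mathcal N(z),\,0\big),
$$

where $\mathcal A$ is linear and $\mathcal N$ is a sum of quadratic and cubic terms. The equation $\mathcal Az=(f,h)$ is (2.2) with $G=0$.

Let $\mathcal D$ range over monomials in $\partial_t$, $\epsilon\partial_m$ and $\epsilon^2\partial_n$. For a spatial norm $V$, write $[f]_V\preceq y$ if $\sup_JE^{-1}\|\mathcal Df\|_V\preceq y$ for each $\mathcal D$. We say that

- a perturbation $z$ has **order** $\kappa$ if $[\eta]_{H^1}+[q]_{L^2}\preceq\epsilon^{3/2+\kappa}$;
- a source $(f,h)$ has **order** $\kappa$ if $[f]_{H^{-1}}+[h]_{L^2}\preceq\epsilon^{3/2+\kappa}$.

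We need two elementary estimates. First, if $z$ has order $\kappa$, then

$$
[(\eta,\nabla\eta,q)]_{L^\infty}\preceq\epsilon^\kappa,\qquad[\partial_m\eta]_{L^\infty}\preceq\epsilon^{\kappa+1/2}.\tag{5.4}
$$

Indeed, Sobolev's inequality on rectangles with sides $\ell_1,\ell_2\le1$ reads

$$
\|f\|_{L^\infty}\le C(\ell_1\ell_2)^{-1/2}\sum_{i,j\le1}\|(\ell_1\partial_m)^i(\ell_2\partial_n)^jf\|_{L^2}.
$$

For the first bound take $(\ell_1,\ell_2)=(\epsilon,\epsilon^2)$. For the second take $(\epsilon,\epsilon)$ and use $(\epsilon\partial_n)\partial_m\eta=(\epsilon\partial_m)\partial_n\eta$.

Second,

$$
\|\partial_mf\|_{H^{-1}}\le C\epsilon^{-1}\sum_{i\le3}\|(\epsilon\partial_m)^if\|_{L^1}.\tag{5.5}
$$

To see this, note that $|\hat f(\xi)|$ is at most $C(1+\epsilon|\xi\cdot m|)^{-3}$ times the sum on the right, and that

$$
\sum_{\xi\in\mathbb Z^2}\frac{1+|\xi\cdot m|^2}{(1+|\xi|^2)(1+\epsilon|\xi\cdot m|)^6}\le C\int_{\mathbb R}\frac{1+|x|}{(1+\epsilon|x|)^6}\,dx\le C\epsilon^{-2}.
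$$

**Lemma 6.** *(i) If $(f,h)$ has order $\kappa$ and $\int h\,da=0$, then $\mathcal A^{-1}(f,h)$ has order $\kappa$.*

*(ii) Each bilinear or trilinear term of $\mathcal N$, evaluated on perturbations of orders $\kappa_i$, has order $\frac12+\sum\kappa_i$.*

**Proof.** (i) Apply $\mathcal D$ to (2.2). By (d), the commutator is bounded in $\mathbb F_*$ by $\Gamma^C$ times the $\mathbb E_*$ norms of lower-order $\mathcal D$-derivatives of the solution. Lemma 5 and induction therefore bound all $\mathcal D$-derivatives in $\mathbb E_*$. To finish, use $\sup_JE^{-2}\|f\|_{L^2}^2\le2\|f\|_*\|\dot f\|_*$.

(ii) Write $X_m=\partial_mX$ and $X_n=\partial_nX$. Then $g_{nn}=|X_m|^2$ and $g_{mn}=-X_m\cdot X_n$, and

$$
\Pi n=\dot X_n|X_m|^2-\dot X_m(X_m\cdot X_n)+X_nS_{nn}+X_mS_{mn}\pm pX_m^\perp,\qquad\det F=\pm X_m\times X_n.\tag{5.6}
$$

The signs depend only on the orientation of $(m,n)$.

Substitute $X+\eta$, $p+q$ and $S+s[\eta]$. Every nonlinear term in (5.6) then contains a factor $\partial_m\eta$ or $\partial_m\dot\eta$, possibly under $\mathcal I$. Estimate that factor by the second bound in (5.4), one other perturbation factor in $L^2$, and any remaining factor in $L^\infty$. The result is $\epsilon^{2+\sum\kappa_i}$ in $L^2$. This treats $\partial_n(\Pi n)$ and the determinant.

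Every nonlinear term in $\Pi m$ has at least two perturbation factors, so it is bounded by $\epsilon^{3+\sum\kappa_i}$ in $L^1$. By (5.5), its $\partial_m$-derivative is bounded by $\epsilon^{2+\sum\kappa_i}$ in $H^{-1}$.

The same bounds hold for $\mathcal D$-derivatives by Leibniz's rule. Products and $\mathcal I$ respect the weight, because $E$ is increasing and $E\le1$. ∎

### Step 4. The layer and its corrections

Let $0\le\chi(t)\le1$ vanish near $t_\Gamma$ and equal $1$ on the right half of $J$, with $|\partial_t^k\chi|\preceq1$. Define

$$
y(t)=\gamma\exp\int_t^T(\sigma_{22}+\alpha)\,dt',\qquad b(t)=-\int_{t_\Gamma}^t\frac{\chi y}{l^2}\,dt',\qquad\vartheta=bS_{*nn}-\mathcal I(bl^2).
$$

Since $\Gamma^{3/4}|J|\to0$, (5.3) gives $\frac12\gamma E\le y\le2\gamma E$. Hence $|\partial_t^kb|\preceq\gamma E$ for all $k$.

From $\dot S_{*nn}+\alpha S_{*nn}=\beta l^2$ we obtain

$$
\dot\vartheta+\alpha\vartheta=\dot bS_{*nn}=-\chi y\,\sigma_{22}=\chi(\dot y+\alpha y).\tag{5.7}
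$$

Thus $(\partial_t+\alpha)(\vartheta-\chi y)=-\dot\chi y$. On the support of $\dot\chi$ we have $y\le2\gamma e^{-(\log\Gamma)^3/2}$. It follows that

$$
\vartheta-\chi y\ \text{ is negligible.}\tag{5.8}
$$

In the local coordinates $a_m=(a-a_*)\cdot m$ and $a_n=(a-a_*)\cdot n$, put

$$
\varphi=\phi(a_m/\epsilon)\,\phi(a_n/\epsilon)\,\phi(a_n/\epsilon^2),\qquad\Phi=\epsilon^2\phi(a_m/\epsilon)\,\phi(a_n/\epsilon)\int_0^{a_n/\epsilon^2}\phi .
$$

The following bounds hold, and they also hold after applying any $\mathcal D$:

$$
\|\varphi\|_{L^1}\le C\epsilon^3,\qquad\|\varphi\|_{L^2}\le C\epsilon^{3/2},\qquad\|\Phi\|_{L^2}+\|\nabla\Phi-\varphi n\|_{L^2}\le C\epsilon^2 .
$$

The leading perturbation is

$$
z_0=(b\,\Phi\,F_*m,\ 0).
$$

It has order $-1/(10r)$, and in particular order $-1/20$.

To compute $\mathcal Az_0$, drop $\ddot\eta_0$, replace $\nabla\Phi$ by $\varphi n$, and freeze the coefficients at $a_*$. The errors have order $\frac12-\frac1{20}$. After these replacements, $\delta X_m=0$ and $\delta X_n=b\varphi F_*m$, so the linearized determinant vanishes. The term $\partial_m(\delta\Pi\,m)$ has order $\frac12-\frac1{20}$ by (5.5). Finally, (5.6) gives

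$$
\delta\Pi\,n=(l^2\dot b+\vartheta)\,\varphi F_*m=(\vartheta-\chi y)\,\varphi F_*m .
$$

Hence $\mathcal Az_0-\mathcal R_*$ has order $9/20$, where

$$
\mathcal R_*=\big(-(\vartheta-\chi y)\,\partial_n\varphi\,F_*m,\ 0\big)
$$

is negligible by (5.8). We leave $\mathcal R_*$ uncorrected and define

$$
\mathcal R_i=\mathcal Az_i+\mathcal N(z_i)-\mathcal R_*,\qquad z_{i+1}=z_i-\mathcal A^{-1}\mathcal R_i .
$$

The second component of $\mathcal R_i$ is $\det(F+\nabla\eta_i)-1$, which has zero mean. By Lemma 6, $\mathcal R_0$ has order $\frac12-\frac3{20}=\frac7{20}$. Since $\mathcal R_{i+1}=\mathcal N(z_{i+1})-\mathcal N(z_i)$, each step gains $\frac12-\frac2{20}$. By induction,

$$
\mathcal R_i\ \text{has order}\ \tfrac7{20}+\tfrac{2i}5,\qquad z_i-z_0\ \text{has order}\ \tfrac7{20}.\tag{5.9}
$$

Let $\tilde Z=Z+(\eta_i,q_i,s[\eta_i])$ on $J$, and $\tilde Z=Z$ before $t_\Gamma$. This is a state. Given any $N'$, we can fix $i=i(N')$ so that, for large $\Gamma$,

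$$
\|\mathcal F(\tilde Z)\|_{C^6}\le\epsilon^{N'},\qquad\|\tilde Z\|_j\preceq\gamma^2\epsilon^{-2j}\quad(j\ge0).\tag{5.10}
$$

Interpolation between $L^2$ and $L^\infty$ gives $[\nabla\eta_i]_{L^r}\preceq\gamma\epsilon^{3/r}$. The changes in $L$ and $\sigma$ have degree at most four in the perturbation. Therefore

$$
\sup_t\|(\tilde L-L,\tilde\sigma-\sigma)(t)\|_{L^r}\preceq\gamma^4\epsilon^{3/r}\le\epsilon^{2/r}.\tag{5.11}
$$

### Step 5. The stress in the layer

For each $a$, define the exact shear

$$
F^\flat=F_*(I+b\varphi\,m\otimes n),\qquad S^\flat=S_*+\mathcal I\big(g(F^\flat)-g(F_*)\big).
$$

Put $Y=\chi y\varphi\ge0$. Then $\det F^\flat=1$ and

$$
L^\flat:=\dot F^\flat(F^\flat)^{-1}=L_*-Y\,e_1\otimes e_2 .
$$

The matrix $\sigma^\flat=F^\flat S^\flat(F^\flat)^\top$ solves $\dot\sigma^\flat=L^\flat\sigma^\flat+\sigma^\flat(L^\flat)^\top-\alpha\sigma^\flat+\beta I$.

Let $d=\sigma^\flat-\sigma_*$, which vanishes at $t_\Gamma$. In the moving frame, $\dot d_{22}=(2L_{22}-\alpha)d_{22}$, so $d_{22}=0$. The other components satisfy

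$$
\begin{aligned}
\dot d_{12}+\alpha d_{12}&=-Y\sigma_{22},\\
\dot d_{11}+(\alpha-2L_{11})d_{11}&=2(L_{12}+L_{21})d_{12}-2Y(\sigma_{12}+d_{12}).
\end{aligned}
$$

By (5.7), $d_{12}=\vartheta\varphi$, which equals $Y$ up to a negligible error. Up to such an error, the right side of the last equation is

$$
-2Y(\sigma_{12}-L_{12}-L_{21}+Y)\le-2Y^2,
$$

by (5.3) and (c). This sign is the reason for the tilt in Step 2. The integrating factor is $1+o(1)$ on $J$, so

$$
d_{11}\le\epsilon\ \text{ everywhere},\qquad d_{11}(T,a_*)\le-\frac{\gamma^2}{C\Gamma}.\tag{5.12}
$$

We now compare $\tilde Z$ with this shear. On the support of $\varphi$, the fields of $Z$ differ from their values at $a_*$ by $\preceq\epsilon$. There, (5.4) and (5.9) give

$$
|\partial_t^k(\tilde F-F^\flat)|+|\tilde p-p|\preceq\epsilon^{7/20}\quad(k\le2),\qquad|\tilde S-S^\flat|\preceq\gamma\epsilon^{7/20}.
$$

Off that support $Y=d=0$, and the same bounds hold with $F,S$ in place of $F^\flat,S^\flat$.

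We have $|\partial_t^k\tilde F|\preceq\gamma$, $|\tilde S|\preceq\gamma^2$ and $\gamma^3\epsilon^{7/20}\le\epsilon^{1/5}$. Hence, up to errors that are uniformly $O(\epsilon^{1/6})$,

$$
\tilde L=L-Y\,e_1\otimes e_2,\qquad\tilde\sigma=\sigma+d,\qquad\tilde p=p,\qquad\tilde\Sigma=\Sigma+d_{11}\,e_1\otimes e_1.\tag{5.13}
$$

In the last formula, the viscous shear stress $-Y$ has cancelled the elastic shear stress $d_{12}$. The first formula also holds after one time derivative.

The formulas (5.13) hold on all of $[0,T]$, with $Y=d=0$ before $t_\Gamma$. Since $\gamma^3\epsilon\le\epsilon^{4/5}$, they remain valid for every state within $\epsilon$ of $\tilde Z$ in $C^3$. By (5.12), every such state has margin at least

$$
3c+\Gamma^{-1}-O(\epsilon^{1/6})\ge3c+(2\Gamma)^{-1}.\tag{5.14}
$$

### Step 6. The new solution

Let $\hat Z$ be obtained from $\tilde Z$ by discarding the spatial frequencies above $\epsilon^{-3}$ in $(\tilde X-a,\tilde p,\tilde S)$. By (5.10), $\hat Z-\tilde Z$ is negligible. By (5.10) and (5.14), Lemma 3 applies to $\hat Z$ with $R=\epsilon^{-13}$, once $N'>13C_0$. It gives a solution $Z'$ with

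$$
\|Z'-\hat Z\|_{L^2L^2}\le2\epsilon^{N'-13C_0},\qquad\|Z'\|_j\le\epsilon^{-13k_j}\quad\text{for all }j.
$$

Now use the space-time interpolation inequality $\|f\|_{C^N}\le C\|f\|_{L^2}^{1/2}\|f\|_{H^{2N+4}}^{1/2}$. Choosing $N'$ large in terms of $N$, we obtain

$$
\|Z'-\tilde Z\|_N\le\epsilon .
$$

In particular, (5.13) and (5.14) hold for $Z'$.

Define $\Gamma'=-\min_a\lambda_-(\sigma'(T,a))$. By (5.12) and (5.13),

$$
\Gamma'\ge\frac{\gamma^2}{C\Gamma}-2\Gamma\ge\gamma^{19/10}\ge2\Gamma .
$$

We check that $Z'$ has level $\Gamma'$.

- Property (a) follows from (5.14).
- Since $d_{22}=0$, we have $\lambda_+(\sigma'(T))\ge e_2\cdot\sigma'(T)e_2\ge-\Gamma-1\ge-(\Gamma')^{3/5}$. This gives (b).
- By (5.13), $|L'|+|\dot L'|+|p'|\preceq\gamma$, while $(\Gamma')^{3/5}\ge\gamma^{57/50}$. This gives (c).
- Since $\epsilon^{-13}=\gamma^{130r}\le(\Gamma')^{130r}$ and $K_j\ge130rk_j$, property (d) holds for all $j$.

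Item 1 of the proposition follows from (d) and the fact that $\tilde Z=Z$ on $[0,t_\Gamma]$. Item 2 follows from (5.11) and $\|Z'-\tilde Z\|_N\le\epsilon$.

For item 3, (5.3) and (5.13) give $e_2\cdot\sigma'(t,a_*)e_2\le-\Gamma/2$ on $J$. Finally, $\Gamma(T-t_{\Gamma'})=o(1)$, so $Y(t_{\Gamma'},a_*)\ge\gamma/4$. By (5.13), $|L'(t_{\Gamma'},a_*)|\ge\Gamma$.

This proves Proposition 4, and with it Theorem 1. ∎
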